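\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{cor}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\fE}{\mathfrak E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bX}{\mathbf X}
\newcommand{\mm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\CLE}{\mathrm{CLE}_6}
\newcommand{\Lip}{\mathrm{Lip}_c}
\DeclareMathOperator{\diam}{diam}
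\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Invariance principle on dynamical percolation]{Invariance principle for variable speed random walks on critical dynamical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the random walk on critical dynamical percolation on the triangular lattice, with rates tuned so that a macroscopic cluster splits and merges on the time scale on which the walk crosses it. We show that the quenched law of the walk converges in path space. The limit is a continuous, time-inhomogeneous Markov process whose law is determined by the continuum dynamical percolation of Garban, Pete and Schramm. It is obtained by running the $\CLE$ Brownian motion on the current clusters. The main tool is an inequality for finite networks with time-dependent conductances. It bounds the error made by freezing the network for short times in terms of the upward drift of its regularized Dirichlet forms. For finite-dimensional distributions, this inequality also extends the invariance principles of Athreya, L\"ohr and Winter and of Croydon to trees and resistance spaces with an evolving metric.
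\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results (Theorems \ref{T:1} and \ref{T:2})}

In 1963 Stone \cite{Stone} proved that a diffusion or birth and death process on its natural scale depends continuously on its speed measure. Athreya, L\"ohr and Winter \cite{ALW} showed the same for trees: when metric measure trees converge, so do the variable speed random walks on them. Croydon \cite{Cro} replaced the tree metric by the effective resistance of a general network. Much of the interest in these theorems comes from de Gennes' \emph{ant in the labyrinth} \cite{dG}, the random walk on a critical percolation cluster, because they reduce its scaling limit to a question about geometry. That question has now been answered in the plane by \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY}, and in high dimensions in \cite{BH,HD}.

In all these results the labyrinth stands still. The standard way to set it in motion is dynamical percolation \cite{HPS}, whose critical planar scaling limit was constructed by Garban, Pete and Schramm \cite{GPS18}. Random walk on dynamical percolation was introduced by Peres, Stauffer and Steif \cite{PSS}. For a fixed update rate it converges to ordinary Brownian motion, and the geometry of the clusters is lost. At criticality there are bounds on its displacement as the rate tends to zero \cite{Gu}, but to our knowledge there is no limit theorem which retains both the geometry and its motion. We prove such a theorem here. We first describe the model and the approximation which identifies the limit.

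Let $\T$ be the triangular lattice and $\T_n:=n^{-1}\T$. Distances and diameters refer to the norm $|\cdot|$ on $\R^2$ which extends the graph distance of $\T$. Closed balls are denoted by $B(x,r)$, and $B_r:=B(0,r)$. An edge is \emph{open} if both its end points are open. The \emph{cluster} $C(x)$ is the component of $x$ in the graph of open edges, so a closed site is a cluster by itself. Let $\alpha_1(n)$ and $\alpha_4(n)$ be the critical one-arm and alternating four-arm probabilities to distance $n$, with the conventions of \cite{DMMY} and \cite{GPS18}, respectively. Let $\rho_n=n^{\beta+o(1)}$ be the normalizing constants for the effective resistance from \cite{DMMY}. It is known that $3/4\le\beta\le4/3$ \cite{MY}. Put
\[
 q_n:=\frac1{n^2\alpha_4(n)},\qquad \nu_n(\{x\}):=\frac1{n^2\alpha_1(n)}\quad(x\in\T_n),\qquad b_n:=\rho_n\,n^2\alpha_1(n).
\]

\begin{definition}[The walk on dynamical percolation]
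Fix $\gamma>0$. In $\omega^n=(\omega^n_t)_{t\ge0}$ the sites of $\T_n$ are initially open with probability $1/2$ and change their states at rate $\gamma q_n$, all independently. Clusters of $\omega^n_t$ are written $C_t(x)$. Given $\omega^n$, the walk $X^n$ jumps along each currently open edge at its position at rate $b_n$. Its conditional law, when started at $x$, is $P^n_x$.
\end{definition}

Thus $X^n$ is a variable speed random walk with speed measure $\nu_n$ and with conductance $\rho_n$ on the open edges. In general, let $\nu$ be a measure with full support on a countable set $V$, and let $c_t(x,y)\ge0$ be symmetric conductances with bounded total jump rates. The variable speed walk has generator $-A_t$ and Dirichlet form $\E_t$, where
\[
 A_tf(x):=\sum_y\frac{c_t(x,y)}{\nu(\{x\})}\bigl(f(x)-f(y)\bigr),\qquad
 \E_t(f):=\langle f,A_tf\rangle=\sum_{\{x,y\}}c_t(x,y)\bigl(f(x)-f(y)\bigr)^2 .
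\]
Here $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\nu)$.

\begin{definition}[The frozen evolution]
For $h>0$ put
\[
 J^h_t:=(1+hA_t)^{-1},\qquad A^h_t:=h^{-1}(1-J^h_t),\qquad \E^h_t(f):=\langle f,A^h_tf\rangle .
\]
The \emph{$h$-walk} has generator $-A^h_t$. At rate $1/h$ it jumps to the point which the walk would reach in the frozen network after an exponential time of mean $h$. Its transition operators are
\begin{equation}\label{e:series}
 U^h_{s,t}:=e^{-(t-s)/h}\sum_{j\ge0}h^{-j}\int_{s<t_1<\dots<t_j<t}J^h_{t_1}\cdots J^h_{t_j}\,dt_1\cdots dt_j .
\end{equation}
\end{definition}

By \cite{GPS18}, $\omega^n$ converges in law to continuum dynamical percolation $\omega^\infty$. We use a coupling in which this convergence is almost sure. At a fixed time $t$, each cluster of $\omega^\infty_t$ is a $\CLE$ gasket. It carries a measure and a diffusion, the \emph{$\CLE$ Brownian motion} of Miller and Yuan \cite{MY}. Let $\mu^\eps_t$ be the sum of the measures of the clusters of diameter at least $\eps$, viewed in the plane. The resolvents of the diffusions define continuum operators $J^h_t$; see \eqref{e:Jcont}. We use these in \eqref{e:series} to define $U^h_{s,t}$ in the continuum.

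\begin{theorem}[Invariance principle]\label{T:1}
Let $\eps>0$, and let $\theta\ge0$ be continuous with compact support. Consider the random finite measures
\[
 \bQ_n:=\sum_{x\in\T_n:\ \diam C_0(x)\ge\eps}\theta(x)\,\nu_n(\{x\})\,P^n_x
\]
on the Skorokhod space of $\R^2$-valued paths on $[0,\infty)$.
\begin{enumerate}
\item[(i)] In probability, $\bQ_n$ converges weakly to a measure $\bQ$ which is a function of $\omega^\infty$. Almost surely, $\bQ$ is carried by continuous paths which are constant on no interval $[0,t]$, $t>0$.
\item[(ii)] For each $t$, almost surely $\sup_{r>0}\mu^r_t=\sup_{r>0}\mu^r_0=:\mu$. For bounded measurable $g$, the limit $U_{s,t}g:=\lim_{h\downarrow0}U^h_{s,t}g$ exists in $L^1(\PP\otimes\mu^r_0)$ on bounded sets, for every $r>0$. The measure $\bQ$ is Markov with these transition operators: for $0\le t_1\le\dots\le t_j$ and bounded continuous $\phi_i$,
\begin{equation}\label{e:fdd}
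 \bQ\Bigl[\prod_{i=1}^j\phi_i(X_{t_i})\Bigr]=\int\theta\;U_{0,t_1}\bigl(\phi_1U_{t_1,t_2}(\phi_2\cdots U_{t_{j-1},t_j}\phi_j)\bigr)\,d\mu^\eps_0 .
\end{equation}
\item[(iii)] The annealed law of $X^n$, started at the origin and conditioned on $\diam C_0(0)\ge\eps$, converges weakly in path space.
\end{enumerate}
\end{theorem}

\begin{remark}[The scaling]
If the walk jumps at unit rate, the sites flip at rate $\gamma q_n/b_n=n^{-127/48-\beta+o(1)}$. At this rate the macroscopic connections change while the walk crosses a cluster of diameter $n$. Some conditioning of the starting point is needed, as in the static case, because a typical site lies in a microscopic cluster.
\end{remark}

Theorem \ref{T:1} does not follow by combining \cite{DMMY} with \cite{GPS18}. In unit time $n^{5/4+o(1)}$ sites flip in the unit ball, and only a bounded number of these flips is visible at any given macroscopic resolution. The others could still affect the walk. Indeed, the literal time-dependent analogue of the theorem of \cite{ALW} is false.

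\begin{example}[The metrics do not determine the limit]\label{ex:swap}
Give the points of $\{0,1/n,\dots,1\}$ mass $1/n$, and give the edges conductances $n$ and $3n$ alternately. The resistance metric converges to $\frac23|x-y|$. Now exchange the two values periodically. The metric has the same limit, uniformly in time. But if the period tends to zero fast enough, Trotter's formula shows that the transition operators are close to those for constant conductance $2n$. Their limit belongs to the metric $\frac12|x-y|$.
\end{example}

Our second result gives a condition which excludes this effect. It requires no ellipticity, and its constants do not depend on the network.

\begin{theorem}[Freezing inequality]\label{T:2}
Let $V$ be finite, and let $(c_t)$ be bounded c\`adl\`ag conductances adapted to a filtration $(\mathcal F_t)$. For each $h\in(0,1]$, assume that $A^h_t-\int_0^tM^h_s\,ds$ is a martingale for some bounded progressive process $M^h$ of operators, and that
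\begin{equation}\tag{D}\label{e:D}
 h\langle g,M^h_tg\rangle\le\kappa(h)\,\E^h_t(g)+\xi^h_t\qquad\text{whenever }\|g\|_\infty\le1,\ \|g\|\le1 .
\end{equation}
Here $\kappa(h)$ is deterministic, $\xi^h_t\ge0$ and $\EE\xi^h_t\le\kappa(h)$. Let $f$ be $\mathcal F_0$-measurable with $\|f\|_\infty\le1$ and $\|f\|\le1$. Let $u$ and $u^h$ solve $\partial_tu=-A_tu$ and $\partial_tu^h=-A^h_tu^h$ with initial value $f$. Then
\[
 \Bigl(\EE\sup_{t\le T}\|u_t-u^h_t\|^2\Bigr)^{1/2}\le4\bigl(h\,\EE\,\E^h_0(f)\bigr)^{1/2}+\sqrt{1+T}\,\sum_{j\ge0}\kappa(2^{-j}h)^{1/2}.
\]
\end{theorem}

The form $\E^h_t$ describes the network at the resolution which the walk explores in time $h$. Condition \eqref{e:D} says that in this time the form grows on average by only a small amount. There is no restriction on how fast it decreases.

The proof of Theorem \ref{T:1} has three parts. We first bound the increase of $\E^h$ caused by opening one site, by correcting a minimizer at the scales on which the site is pivotal. Summing over sites gives \eqref{e:D} with $\kappa(h)=Ch^{1/8}$. The same bound provides functions of the pair (environment, position) with small energy, and these give tightness. Finally, the $h$-walk involves only frozen configurations, so it converges by the static theorem, and Theorem \ref{T:2} allows us to send $h$ to zero. The percolation results we rely on, including those of the recent preprints \cite{DMMY,MY}, are stated in Subsection \ref{S:known}.

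Section \ref{S:forms} contains the proof of Theorem \ref{T:2}. Section \ref{S:static} collects estimates for a single critical configuration, and Section \ref{S:flip} verifies \eqref{e:D}. We prove tightness in Section \ref{S:tight}, identify the limit in Section \ref{S:ident}, and complete the proof of Theorem \ref{T:1} in Section \ref{S:proof}. Section \ref{S:examples} treats evolving trees and discusses earlier work.

\section{The variable speed walk and its Dirichlet forms}\label{S:forms}

\subsection{The regularized form}
We drop the time index. The operator $J^h$ is a symmetric Markov kernel, and $A^h=AJ^h$. For $v:=J^hg$ and any $\psi\in L^2(\nu)$, expanding the squares gives
\begin{equation}\label{e:var}
 \E(v+\psi)+h^{-1}\|v+\psi-g\|^2=\E^h(g)+\E(\psi)+h^{-1}\|\psi\|^2 .
\end{equation}
So $\E^h(g)=\min_w\{\E(w)+h^{-1}\|w-g\|^2\}$, which is increasing in the conductances. In particular,
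\begin{equation}\label{e:basic}
 \E(J^hg)\le\E^h(g)\le\E(g),\qquad \|g-J^hg\|^2\le h\E^h(g)\le\|g\|^2 .
\end{equation}
If $\tilde\E\ge\E$ is a second form, we may take $v+\psi=\tilde J^hg$ in \eqref{e:var} and obtain
\begin{equation}\label{e:mono}
 \|\tilde J^hg-J^hg\|^2\le h\bigl(\tilde\E^h(g)-\E^h(g)\bigr).
\end{equation}

\subsection{The freezing inequality}

\begin{proof}[Proof of Theorem \ref{T:2}]
All the evolutions contract $\|\cdot\|$ and $\|\cdot\|_\infty$. Moreover, $2\int_0^T\E^h_t(u^h_t)\,dt\le\|f\|^2\le1$. Put $a_t:=A^h_tu^h_t$. As $u^h$ is adapted and Lipschitz in time, the product rule shows that
\[
 \E^h_t(u^h_t)+2\int_0^t\|a_s\|^2\,ds-\int_0^t\langle u^h_s,M^h_su^h_s\rangle\,ds
\]
is a martingale. By \eqref{e:D},
\begin{equation}\label{e:maxreg}
 2h\,\EE\int_0^T\|a_t\|^2\,dt\le h\,\EE\,\E^h_0(f)+(1+T)\kappa(h).
\end{equation}

Next we use the classical monotonicity argument for Yosida approximations \cite{Bre}. Put $a':=A^{h/2}u^{h/2}$ and $w:=J^hu^h-J^{h/2}u^{h/2}$. Then $a-a'=Aw$ and $u^h-u^{h/2}=w+ha-\frac h2a'$. Since $\langle Aw,w\rangle\ge0$,
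\[
 \partial_t\|u^h-u^{h/2}\|^2\le-2\langle a-a',ha-\tfrac h2a'\rangle
 =h\bigl(-2\|a\|^2+3\langle a,a'\rangle-\|a'\|^2\bigr)\le\tfrac h4\|a\|^2 .
\]
Together with \eqref{e:maxreg} and $\E^h_0\le\E_0$ this gives
\begin{equation}\label{e:dyadic}
 \EE\sup_{t\le T}\|u^h_t-u^{h/2}_t\|^2\le\tfrac18\bigl(h\,\EE\,\E_0(f)+(1+T)\kappa(h)\bigr).
\end{equation}

Now replace $f$ by $J^h_0f$. By \eqref{e:basic}, this changes each of $u_t$ and $u^h_t$ by at most $(h\E^h_0(f))^{1/2}$ in norm, and the new initial value has energy at most $\E^h_0(f)$. Apply \eqref{e:dyadic} to it with $2^{-j}h$ in place of $h$, and sum the square roots over $j\ge0$. As $V$ is finite, $u^{h'}\to u$ when $h'\to0$, and the claim follows.
\end{proof}

\begin{remark}[Random vertex sets]\label{R:random}
The proof is unchanged if $V$ and the bounds on $c$ and $M^h$ are $\mathcal F_0$-measurable. One first conditions on $\mathcal F_0$ when deriving \eqref{e:maxreg}.
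\end{remark}

\subsection{The joint process}\label{S:joint}
We return to percolation, and index forms and operators by the configuration $\omega$. Let $\omega^x$ be $\omega$ flipped at $x$. For a ball $D$, the \emph{$D$-dynamics} is obtained by suppressing all flips outside $D$. Given the states outside $D$, the pair $\bX_t:=(\omega_t,X_t)$ then moves in a finite set, because critical clusters are finite.

For both the full dynamics and the $D$-dynamics, $\bX$ is reversible with respect to the $\sigma$-finite measure $\mm:=\PP\otimes\nu_n$. Let $\bP$ be the path measure with initial measure $\mm$. The Dirichlet form of $\bX$ is
\[
 \fE(F):=\EE\,\E_\omega\bigl(F(\omega,\cdot)\bigr)+\fE^{\rm env}(F),\qquad
 \fE^{\rm env}(F):=\gamma q_n\,\EE\sum_{x\in D\text{ closed}}\|F(\omega^x,\cdot)-F(\omega,\cdot)\|^2,
\]
where $D=\R^2$ for the full dynamics.

We realize the $h$-walk through an \emph{alternating process}, whose phases have independent exponential lengths of mean $h$. In the first phase the environment moves and the walker rests. In the second the environment is paused and the walker moves, and so on. Deleting the phases of the second kind gives the $h$-walk. The alternating process, including its phase, is reversible for $\mm$ times counting measure. A function $F$ which does not depend on the phase has energy $\fE(F)$, for every $h$. We also use the \emph{resting walker}, which never moves.

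\begin{lemma}[Maximal inequality]\label{L:max}
Let $F$ be bounded. For the $D$-dynamics and each of the three joint processes,
\[
 \bP\Bigl[\sup_{t\le T}|F(\bX_t)-F(\bX_0)|^2\Bigr]\le CT\,\fE(F),
\]
where $C$ is universal. The sum of the jumps of $F(\bX)$ caused by flips satisfies the same bound with $\fE^{\rm env}(F)$. The statement also holds for the full dynamics if $F(\omega,x)$ depends on finitely many sites and vanishes for $x$ outside a ball.
\end{lemma}

\begin{proof}
This is the argument of Lyons and Zheng \cite{LZ}. In either case we consider a sum $S_t=\sum_{s\le t}a(\bX_{s-},\bX_s)$ with $a$ antisymmetric. Let $N$ be its martingale part, and let $\hat N$ be the corresponding martingale for the stationary process reversed at $T$. The compensators cancel, so $2S_t=N_t-(\hat N_T-\hat N_{(T-t)-})$. Now apply Doob's inequality.
\end{proof}

\section{Preliminaries on critical percolation}\label{S:static}

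\subsection{Known results}\label{S:known}
Besides the RSW, FKG and BK inequalities we use the following facts.

\smallskip\noindent\textbf{(P1)} \emph{Arms} \cite{LSW,SW,Nol}. Arm probabilities are quasi-multiplicative. For an annulus with radii $1\le r<R$, the one-arm and four-arm probabilities are $(r/R)^{5/48+o(1)}$ and $(r/R)^{5/4+o(1)}$ as $R/r\to\infty$.

\smallskip\noindent\textbf{(P2)} \emph{The static limit} \cite{DMMY}. Equip each cluster of critical percolation on $\T_n$ with its resistance metric for conductances $\rho_n$, the measure $\nu_n$, and its embedding in the plane. Jointly with the configuration, the macroscopic clusters converge in law in the spatial Gromov--Hausdorff--Prokhorov topology. Each limit $(C,R_C,\mu_C,\pi_C)$ is a compact resistance space with a finite measure of full support and a continuous map into the plane. These limits are functions of the continuum configuration, and only finitely many of diameter at least $\eps$ meet a given ball. By \cite{Cro}, the embedded walks on the clusters converge whenever their starting points do.

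\smallskip\noindent\textbf{(P3)} \emph{The dynamical limit} \cite{GPS18}. The process $\omega^n$ converges in law to $\omega^\infty$ in the Skorokhod space over the space of quad-crossing configurations.

\smallskip
In \cite[Theorem 1.1]{DMMY}, (P2) is formulated for the clusters of a parallelogram. The limits are identified there as functions of the limiting loop ensemble, namely the resistance metric of \cite{MY} and the cluster measure of \cite{GPS13}. The loop ensemble and the quad-crossing configuration determine each other; see \cite[Section 2.3]{GPS13} and \cite[Section 6]{HS}. Viewing the same cluster in two nested parallelograms shows that $\rho_{\lfloor\lambda n\rfloor}/\rho_n$ has a positive limit for every $\lambda>0$. Hence $\rho$ is regularly varying, with index $\beta$ by \cite[Corollary 1.2]{DMMY}. The whole-plane statement follows by taking large parallelograms.

By Potter's bounds and (P1), for every $\eta>0$ and all $1\le m\le4n$, with $s=m/n$,
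\begin{equation}\label{e:potter}
 s^{-\beta}\frac{\rho_m}{\rho_n},\quad s^{5/48}\frac{\alpha_1(m)}{\alpha_1(n)},\quad s^{5/4}\frac{\alpha_4(m)}{\alpha_4(n)}\quad\text{all lie in }[C_\eta^{-1}s^\eta,\,C_\eta s^{-\eta}].
\end{equation}

By stationarity, $\omega^\infty$ has no fixed discontinuity. So $\omega^n_t\to\omega^\infty_t$ almost surely in our coupling, for each $t$. As the limits in (P2) are functions of $\omega^\infty_t$, the convergence (P2) then holds \emph{in probability} at every fixed time.

\subsection{Bounds at all scales}
Fix $\delta:=1/100$. A \emph{scale} is a number $s=2^j/n\le4$ with an integer $j\ge0$. We write $\E_\omega(v;B)$ for the energy of $v$ on the edges inside $B$. Constants $C$ and $c$ never depend on $n$.

\begin{definition}[Important sites]
Let $I_s:=\T_n$ for $s\le2/n$. For larger scales, $x\in I_s$ if the open graph on $B(x,s)\setminus\{x\}$ has two components, each of which contains a neighbour of $x$ and a site at distance $s$ from $x$.
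\end{definition}

The sets $I_s$ decrease in $s$. For $s\ge4/n$, a site of $I_s$ has four alternating arms to distance $s$. The main result of this section is the following.

\begin{proposition}[Bounds at all scales]\label{P:Z}
For every $L$ there are random variables $Z=Z_n(\omega)\ge1$, with all moments bounded in $n$, such that for all sites $x\in B_L$ and all scales $s$:
\begin{enumerate}
\item[(a)] $q_n\,\#(I_s\cap B(x,s))\le Zs^{3/4-\delta}$.
\item[(b)] $\nu_n\{y\in B(x,s):\diam C(y)\ge s\}\le Zs^{91/48-\delta}$.
\item[(c)] If an open path of diameter at most $s$ joins $x$ to $y$, then for all $v$,
\[ |v(x)-v(y)|^2\le Zs^{\beta-\delta}\,\E_\omega\bigl(v;B(x,9s)\bigr).\]
\item[(d)] If $s\ge4/n$, there is $\chi\colon\T_n\to[0,1]$ which equals $1$ on $B(x,1/n)$, vanishes at distance at least $s$ from $x$, and satisfies $\E_\omega(\chi)\le Zs^{-\beta-\delta}$.
\item[(e)] If $h\le1$ and $\omega'$ differs from $\omega$ in at most one site, then
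\[ \sum_yJ^h_{\omega'}(x,y)\,(|x-y|\wedge1)\le Zh^{1/8}.\]
\end{enumerate}
\end{proposition}

Superpolynomial tail bounds for resistances are already proved in \cite{DMMY}. We derive the versions we need from (P2), so that no further input is required. In the following three lemmas the mesh, the conductances and the jump rates equal $1$, and $m$ is a power of two.

\begin{lemma}[Arm counts]\label{L:arms}
Let $j\in\{1,4\}$, and let $N$ count the sites of $B(z,2m)$ with $j$ arms to distance $m/2$. Then $\EE N^p\le C_p(m^2\alpha_j(m))^p$ for every integer $p\ge1$.
\end{lemma}

\begin{proof}
The argument is standard; compare \cite{Kiss}. Given $y_1,\dots,y_p$, put $\ell_i:=m\wedge\min_{k<i}|y_i-y_k|$. Call a dyadic $r\in[8,m/8]$ clean if no $|y_i-y_k|$ lies in $[r/8,8r]$. All but $C_p$ of these radii are clean. For each maximal run $[r,r']$ of clean radii and each $i$ with $\ell_i>r$, take the annulus with radii $r,r'$ around $y_i$. These annuli are disjoint. By quasi-multiplicativity, the probability that all $y_i$ are counted is at most $C_p\prod_i\alpha_j(\ell_i)$, where $\alpha_j(0):=1$. Now sum over $y_p,\dots,y_1$ in this order. By \eqref{e:potter}, each sum contributes at most $C_pm^2\alpha_j(m)$.
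\end{proof}

Call a component of the open graph on $B(z,4m)$ a \emph{$(z,m)$-piece} if its diameter is at least $m$. Let $S(z,m)$ be the sum of the resistance diameters of the $(z,m)$-pieces, with resistances computed in the open graph on $B(z,8m)$.

\begin{lemma}[Moments of the resistance]\label{L:res}
All moments of $S(z,m)/\rho_m$ are bounded in $m$.
\end{lemma}

\begin{proof}
We first show tightness. Given the states in $B(z,4m)$, the variable $S(z,m)$ is decreasing in the other states. So is the event $G$ that $B(z,8m)\setminus B(z,4m)$ contains a closed circuit around $z$. By FKG and RSW,
\[ \PP\bigl(S(z,m)>t\bigr)\le C\,\PP\bigl(S(z,m)>t,\ G\bigr). \]
On $G$ each piece belongs to a cluster contained in $B(z,8m)$. After division by $\rho_m$, the largest resistance diameter of these clusters is tight by (P2). The number of pieces is tight by BK and RSW.

Let $K\ge64$ be a power of two. Let $N(z)$ be the maximal number of disjoint open crossings of $B(z,16m)\setminus B(z,8m)$. It is independent of $S(z,m)$ and has uniformly geometric tails. We claim that
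\begin{equation}\label{e:subadd}
 S(0,Km)\le\sum_{z\in m\T\cap B_{5Km}}N(z)S(z,m).
\end{equation}
Every edge of a $(0,Km)$-piece $\Gamma$ lies in a $(z,m)$-piece for one of these $z$. So two sites of $\Gamma$ are linked by a chain of distinct small pieces which meet $\Gamma$, with consecutive pieces intersecting. The triangle inequality and Rayleigh's monotonicity bound their resistance by the sum along the chain. At most $N(z)$ large pieces meet $B(z,4m)$, which proves \eqref{e:subadd}.

The right side of \eqref{e:subadd} splits into a bounded number of sums of at most $CK^2$ independent terms. For independent $Y_i\ge0$, the Hoffmann-J\o rgensen inequality \cite[Proposition 6.8]{LT} gives $\|\sum Y_i\|_p\le C_p(\|\max Y_i\|_p+t_0)$ whenever $\PP(\sum Y_i>t_0)\le4^{-p}/2$. Apply it to the terms $N(z)S(z,m)/\rho_m$. By tightness, $t_0$ can be chosen independently of $m$. With $\sigma_m:=\|S(0,m)/\rho_m\|_p$ and $\rho_m/\rho_{Km}\le CK^{-1/2}$, we get
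\[ \sigma_{Km}\le C_pK^{2/p-1/2}\sigma_m+C_{p,K}. \]
For $p\ge8$ and large $K$ the coefficient of $\sigma_m$ is less than one. Hence $\sup_m\sigma_m<\infty$.
\end{proof}

Given $A>0$, call $z\in m\T$ \emph{good} if the following two conditions hold.
\begin{enumerate}
\item[(G1)] Some $\chi_z\colon\T\to[0,1]$ equals $1$ on $B(z,2m)$, vanishes off $B(z,3m)$, and has energy at most $A/\rho_m$.
\item[(G2)] From every site of $B(z,2m)$, the walk leaves $B(z,3m)$ before an independent exponential time of mean $b_m/A$ with probability at most $1/2$.
\end{enumerate}
This depends only on the states in $B(z,4m)$.

\begin{lemma}[Good boxes]\label{L:good}
As $A\to\infty$, $\PP(z\text{ is good})\to1$ uniformly in $m$.
\end{lemma}

\begin{proof}
Take $z=0$ and rescale to mesh $1/m$, conductance $\rho_m$ and measure $\nu_m$. By Skorokhod's representation, it suffices to find one $A$ for all $m$ along a realization on which (P2) holds. Consider the clusters which meet both $B_2$ and $B_3^c$. Their number is bounded. Uniformly in $m$, they have bounded covering numbers at each fixed resistance radius, and their balls of that radius have masses bounded below. There is also $\vartheta>0$ such that sites at planar distance at least $1$ have resistance at least $\vartheta$.

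In such a cluster $C$, choose $\vartheta/16$-nets $(a_i)$ of $C\cap B_2$ and $(a'_j)$ of $C\setminus B_3$ of bounded size. Let $g_{ij}$ be the potential with $g_{ij}(a_i)=1$ and $g_{ij}(a'_j)=0$. Its energy is at most $1/\vartheta$. Since $|f(x)-f(y)|^2\le R(x,y)\E(f)$ for all $f$, the function $g:=\max_i\min_jg_{ij}$ is at least $3/4$ on $C\cap B_2$ and at most $1/4$ on $C\setminus B_3$. Let $\chi$ be $2g-1/2$, truncated to $[0,1]$. On every other cluster, put $\chi=1$ if it meets $B_2$ and $\chi=0$ otherwise. Then $\E(\chi)\le A_0$ for some $A_0$ independent of $m$, which gives (G1).

Let $w(y):=E_ye^{-\lambda\tau}$, where $\tau$ is the exit time from $B_3$. Testing the equation for $w$ against $\chi^2w$ gives
\[ \E(\chi w)+\lambda\|\chi w\|^2=\sum_{\{x,y\}}c(x,y)\,w(x)w(y)\bigl(\chi(x)-\chi(y)\bigr)^2\le A_0 . \]
If $w(y)>1/2$ for some $y\in B_2$, then $C(y)$ meets $B_3^c$, and $\chi w\ge1/4$ on the resistance ball of radius $1/(16A_0)$ around $y$. For large $\lambda$ this contradicts the lower mass bound. This gives (G2).
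\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Z}]
We continue in lattice units. Suppose that variables $Y(z,m)$ have uniformly bounded moments of all orders, and let $\eta>0$. By a union bound,
\begin{equation}\label{e:sup}
 \sup\bigl\{(m/n)^\eta Y(z,m):\ m\le4n\text{ dyadic},\ z\in m\T\cap B_{(L+12)n}\bigr\}
\end{equation}
then has all moments bounded in $n$. Together with Lemma \ref{L:arms} and \eqref{e:potter} this proves (a) and (b). An open path from $x$ with diameter in $[m,2m)$ lies in a $(z,m)$-piece with $|z-x|\le m$. So (c) follows in the same way from Lemma \ref{L:res}.

Join points of $m\T$ at distance at most $3m$. Let $k(z,m)$ be the least $k\ge1$ such that, on every self-avoiding path from $z$ with at least $k$ vertices, at least half of the vertices are good. By Lemma \ref{L:good}, finite-range dependence and path counting, we can fix $A$ so that $k(z,m)$ has uniformly exponential tails. By \eqref{e:sup}, $k(z,m)\le Z'(4n/m)^{\eta}$ for all relevant $z$ and $m$, where $\eta:=\delta/16$ and $Z'\ge1$ has bounded moments. Let $\pi(y)$ be a point of $m\T$ nearest to $y$. If a lattice path leads from $y$ to distance $3mk$, its image under $\pi$ contains a self-avoiding path from $\pi(y)$ with at least $k$ vertices.

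\emph{Proof of} (d). Put $M:=sn$, and let $K$ be the least power of two with $K\ge(24Z')^2(4/s)^{2\eta}$. If $K>M$, take the indicator of $B(x,1)$, whose energy is at most $18\le CK^4/\rho_M$. Otherwise put $m:=M/K$, so that $k(z,m)\le K/24$. Every lattice path from $x$ to distance $M$ then contains a site $y$ with $M/3\le|y-x|\le2M/3$ and $\pi(y)$ good. Let $\bar\chi$ be the maximum of the functions $\chi_{\pi(y)}$ over all such $y$. It is supported in $\{M/6\le|\cdot-x|\le5M/6\}$, and $\{\bar\chi=1\}$ separates $x$ from distance $M$. Raising $\bar\chi$ to $1$ on the lattice component of $x$ in $\{\bar\chi<1\}$ does not increase its energy, which is at most $CK^2/\rho_m\le CK^4/\rho_M$. In both cases, multiplication by $\rho_n$ gives the bound $CZ'^8s^{-\beta-\delta}$.

\emph{Proof of} (e). By \eqref{e:potter} and $\beta\le4/3$, we have $b_m/b_n\ge c(m/n)^{7/2}$. We may assume that $h$ is small. If $h<n^{-4}$, the probability of any jump is at most $6b_nh\le Ch^{1/8}$. Otherwise choose $m$ with $s=m/n\in(h^{1/4}/2,h^{1/4}]$, so that $hb_n\le b_m/A$.

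Start a trial whenever no trial is running and the walk is at a site $y$ such that $\pi(y)$ is good and $\omega'=\omega$ on $B(\pi(y),4m)$. End the trial when the walk leaves $B(\pi(y),3m)$. During one trial the projection of the walk visits a bounded number of points. To reach distance $3mk$ with $k\ge k(\pi(x),m)$, the walk must therefore complete at least $ck-C$ trials. By (G2) and the strong Markov property, it does so before the exponential time with probability at most $C2^{-ck}$. The rescaled mean displacement is thus at most $Cs\,k(\pi(x),m)\le CZ's^{1/2}\le CZ'h^{1/8}$.
\end{proof}

We always take $L$ large enough for the region at hand. By covering it with balls, (a) and (b) give, within that region,
\begin{equation}\label{e:counts}
 q_n\,\#I_s\le CZs^{-5/4-\delta},\qquad \nu_n\{\diam C(\cdot)\ge s\}\le CZs^{-5/48-\delta},\qquad \nu_n(\Gamma)\le CZs^{91/48-\delta}.
\end{equation}
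Here $\Gamma$ is any connected subset of a cluster with $\diam\Gamma\le s$. For the last bound use (b) at a scale comparable to $\diam\Gamma$, or \eqref{e:potter} if $\Gamma$ is a single site.

\section{The effect of a single flip}\label{S:flip}

\begin{proposition}[Total influence]\label{P:flip}
For every ball $D$ there are random variables $W=W_n(\omega)\ge1$, with all moments bounded in $n$, such that for all $h\le1$ and all finitely supported $g$ with $\|g\|_\infty\le1$,
\[
 q_n\sum_{x\in D\ \mathrm{closed}}\bigl(\E^h_{\omega^x}(g)-\E^h_\omega(g)\bigr)\le W\bigl(\E^h_\omega(g)+h^{-7/8}\bigr).
\]
\end{proposition}

\begin{proof}
Put $v:=J^h_\omega g$, so that $|v|\le1$, and let $\Delta_x$ be the summand. Using $v$ as a competitor gives $\Delta_x\le24\rho_n$. If $h^{1/4}<4/n$, the left side is therefore at most $Cq_nn^2\rho_n\le Cn^3\le Ch^{-3/4}$. Otherwise let $\ell\ge4/n$ be the largest scale not exceeding $h^{1/4}$.

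Fix a closed site $x\in D$ and let $N:=B(x,1/n)$, a set of seven sites. If $v+\psi$ is constant on $N$, the edges created by opening $x$ carry no energy. By \eqref{e:var}, we then have
\begin{equation}\label{e:Q}
 \Delta_x\le Q(\psi):=\E_\omega(\psi)+h^{-1}\|\psi\|^2 .
\end{equation}
We construct such a $\psi$ scale by scale.

For $4/n\le s\le\ell$, let $\Pi_s$ be the partition of $N$ according to the components of the open graph on $B(x,s)$. For a block $b\in\Pi_s$, let $\psi_{s,b}$ be the indicator of its component, multiplied by the function $\chi$ of Proposition \ref{P:Z}(d). Since $\chi$ vanishes at distance $s$, this product has energy at most $\E_\omega(\chi)$. For $s=2/n$, let $\Pi_s$ consist of singletons and put $\psi_{s,b}:=\one_b$. In all cases $\psi_{s,b}=\one_b$ on $N$, and by \eqref{e:counts},
\begin{equation}\label{e:Qpsi}
 Q(\psi_{s,b})\le CZ\bigl(s^{-\beta-\delta}+h^{-1}s^{91/48-\delta}\bigr).
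\end{equation}

Order $N$, and let $w_s(a)$ be the value of $v$ at the first site of the $\Pi_s$-block of $a\in N$. Then $w_{2/n}=v$ on $N$. The difference $w_{2s}-w_s$ is constant on the blocks of $\Pi_s$. It vanishes unless $\Pi_{2s}\ne\Pi_s$. This happens for at most six scales, and it forces $x\in I_s$. Each value of $w_{2s}-w_s$ is an increment of $v$ along an open path in $B(x,2s)$. By Proposition \ref{P:Z}(c),
\begin{equation}\label{e:coef}
 |w_{2s}-w_s|^2\le4\wedge CZs^{\beta-\delta}\,\E_\omega\bigl(v;B(x,37s)\bigr).
\end{equation}

Let $\sigma$ be the least scale with $x\notin I_\sigma$, and put $\sigma:=\ell$ if $x\in I_\ell$. The function
\[ v+\sum_{2/n\le s<\sigma}\ \sum_{b\in\Pi_s}(w_{2s}-w_s)(b)\,\psi_{s,b} \]
equals $w_\sigma$ on $N$. One more correction makes it constant there. If $x\in I_\ell$, we subtract $\sum_bw_\ell(b)\psi_{\ell,b}$. Otherwise $x\in I_{\sigma/2}\setminus I_\sigma$, and all but at most one of the components belonging to $\Pi_\sigma$ are entire clusters contained in $B(x,\sigma)$. On these clusters we add constants of modulus at most $2$. This costs no energy, and their masses are at most $CZ\sigma^{91/48-\delta}$.

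The total correction $\psi$ has at most $49$ non-zero terms. By \eqref{e:Q}--\eqref{e:coef},
\[
 \Delta_x\le CZ^2\sum_{s\le\ell}\one_{I_s}(x)\Bigl(s^{-2\delta}\E_\omega\bigl(v;B(x,37s)\bigr)+h^{-1}s^{91/48-\delta}\Bigr)+CZ\,\one_{I_\ell}(x)\,\ell^{-\beta-\delta}.
\]
Now sum over $x$. By Proposition \ref{P:Z}(a), an edge lies in $B(x,37s)$ for at most $CZq_n^{-1}s^{3/4-\delta}$ sites $x\in I_s\cap D$. Using also \eqref{e:counts}, we get
\[
 q_n\sum_x\Delta_x\le CZ^3\Bigl(\E_\omega(v)\sum_{s\le\ell}s^{3/4-3\delta}+h^{-1}\sum_{s\le\ell}s^{31/48-2\delta}+\ell^{-5/4-\beta-2\delta}\Bigr).
\]
Both sums are geometric, and $\E_\omega(v)\le\E^h_\omega(g)$. The last two terms are at most $Ch^{-1}\ell^{1/2}+\ell^{-3}\le Ch^{-7/8}$.
\end{proof}

\begin{cor}[The drift condition]\label{C:drift}
The $D$-dynamics satisfies \eqref{e:D} with $\kappa(h)=Ch^{1/8}$.
\end{cor}

\begin{proof}
The drift of $A^h$ is $M^h=\gamma q_n\sum_{x\in D}(A^h_{\omega^x}-A^h_\omega)$. Closing a site decreases $\E^h$. For $g$ as in \eqref{e:D} we have $h\E^h_\omega(g)\le1$, and therefore
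\[
 h\langle g,M^hg\rangle\le\gamma W\bigl(h\E^h_\omega(g)+h^{1/8}\bigr)
 \le h^{1/8}\E^h_\omega(g)+\gamma Wh^{1/8}+\gamma W\one\{\gamma W>h^{-7/8}\}.
\]
The last two terms have expectation at most $Ch^{1/8}$.
\end{proof}

\section{Tightness}\label{S:tight}

For integers $k\ge1$ put
\[ K_t(k):=\{x\in\T_n\cap[-k,k)^2:\ \diam C_t(x)\ge1/k\}. \]
By \eqref{e:counts}, all moments of $\nu_n(K_t(k))$ are bounded in $n$. Its mean is bounded below by RSW. Let $\bP^k$ be the restriction of $\bP$ to $\{X_0\in K_0(k)\}$. The aim of this section is the following result.

\begin{proposition}[Tightness]\label{P:tight}
The laws of $X^n$ under $\bP^k$ are tight. Every limit point is carried by continuous paths which are constant on no interval $[0,t]$, $t>0$.
\end{proposition}

Let $\Lip$ denote the Lipschitz functions with compact support which are bounded by $1$. Their energies $\E_\omega(\phi)$ diverge with $n$, so we first replace them by functions which depend on the environment.

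\begin{lemma}[Test functions]\label{L:test}
Let $\phi\in\Lip$, consider the $D$-dynamics, and put $F_h(\omega,x):=J^h_\omega\phi(x)$ for $h\le1$. Then
\begin{equation}\label{e:Eh}
 \|F_h(\omega,\cdot)-\phi\|_\infty\le CZh^{1/8},\qquad h\E^h_\omega(\phi)\le CZ^2h^{1/16}.
\end{equation}
Moreover, there are functions $H_h$ such that, $\mm$-almost everywhere,
\[ |F_h+H_h-\phi|\le Ch^{1/16},\qquad\text{and}\qquad \fE^{\rm env}(F_h)+\fE(H_h)\le Ch^{1/16}. \]
\end{lemma}

\begin{proof}
On a large ball around $\supp\phi$, the first bound is Proposition \ref{P:Z}(e). It extends to all sites by the maximum principle. It also holds for every $F_h(\omega^x,\cdot)$, with the same $Z=Z(\omega)$. As the frozen walk stays in its cluster, we also have $|F_h-\phi|\le C(\diam C(\cdot)\wedge1)$. Taking the geometric mean and using \eqref{e:counts},
\[
 h\E^h_\omega(\phi)=\langle\phi,\phi-F_h\rangle\le C(Zh^{1/8})^{1/2}\int_{\supp\phi}(\diam C(x)\wedge1)^{1/2}\,\nu_n(dx)\le CZ^2h^{1/16}.
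\]
By \eqref{e:basic}, \eqref{e:mono} and Proposition \ref{P:flip}, it follows that
\begin{equation}\label{e:Gamma}
 h\E_\omega(F_h)+q_n\sum_{x\in D\text{ closed}}\|F_h(\omega^x,\cdot)-F_h(\omega,\cdot)\|^2\le CWZ^2h^{1/16}.
\end{equation}
This bounds $\fE^{\rm env}(F_h)$.

Put $G_h:=\Phi_h(F_{h/2}-F_h)$, where $\Phi_h(a):=\operatorname{sgn}(a)(|a|-h^{1/16})_+$. Unless $CZ(\omega)>h^{-1/16}$, this function vanishes identically at $\omega$ and at every $\omega^x$. Since $\Phi_h$ is a contraction, \eqref{e:Gamma} gives
\[ \fE(G_h)\le Ch^{-1}\,\EE\bigl[WZ^2;\ CZ>h^{-1/16}\bigr]\le Ch . \]
Put $H_h:=\sum_{j\ge0}G_{2^{-j}h}$. For fixed $n$ we have $|F_{h'}-\phi|\le12b_nh'$, so this sum is finite and $\phi-F_h=\sum_{j\ge0}(F_{2^{-j-1}h}-F_{2^{-j}h})$. Both claims on $H_h$ follow by summing geometric series.
\end{proof}

The mass $\nu_n(B_1)$ diverges, and almost all of it lies in small clusters. We must therefore exclude that the walk escapes into small clusters, as well as to infinity.

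\begin{lemma}[Confinement]\label{L:conf}
Fix $k$ and $T$, and consider the full dynamics. For the walk, for the resting walker, and for the $h$-walk uniformly in $h$,
\begin{enumerate}
\item[(i)] $\lim_{R\to\infty}\sup_n\bP^k(X\text{ leaves }B_R\text{ by time }T)=0$,
\item[(ii)] $\lim_{k'\to\infty}\limsup_n\bP^k(X_t\notin K_t(k')\text{ for some }t\le T)=0$.
\end{enumerate}
For the $h$-walk, {\rm(i)} includes the sites visited while the environment is paused.
\end{lemma}

\begin{proof}
The time which the alternating process needs to advance the environment by $T$ has mean $2T$, and it is independent of the initial state. By Markov's inequality we may thus work with the three joint processes of Subsection \ref{S:joint} on a fixed interval $[0,T']$.

(i) Apply Lemma \ref{L:test} with $D=B_3$ and a function $\phi$ which equals $1$ on $B_1$ and vanishes off $B_2$. Fix the parameter $h$ of that lemma so that $Ch^{1/16}\le1/4$. Truncate $2(F_h+H_h)-1/2$ to $[0,1]$, and average the result over the states of the sites outside $D$. This gives a function $\chi(\omega,x)$ which equals $1$ for $x\in B_1$, vanishes for $x\notin B_2$, and depends only on the states in $D$. It varies only along edges inside $D$. By convexity, $\fE(\chi)\le C$, now for the full dynamics.

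Let $\mathcal R$ be the set of sites visited by time $T'$. By Lemma \ref{L:max}, the $\bP$-measure of the event that $\mathcal R$ meets both $B_1$ and $B_2^c$ is at most $CT'$. A connected set of diameter at least $r>4$ has at least $crn^2$ lattice translates which meet both sets. Translation invariance gives
\[ crn^2\,\bP(X_0=0,\ \diam\mathcal R\ge r)\le CT'. \]
Summing over the $O(k^2n^2)$ possible starting points proves (i).

(ii) Choose $R$ according to (i), and let $k'$ be large. For large $n$, take a scale $\ell\in[2/k',4/k')$ and put
\[ \Theta(\omega,x):=1\wedge\ell^{-1}\diam C(x). \]
This function is constant on clusters and is determined by the states in $B(x,\ell)$. Until the walker leaves $B_R$ we may therefore use the $D$-dynamics with $D=B_{R+2}$. Under $\bP^k$, $\Theta$ starts at $1$, and it must drop below $1/2$ for the walker to leave $K_t(k')$. By Lemma \ref{L:max} it suffices to show that $\fE(\Theta)=\fE^{\rm env}(\Theta)\le C\ell^{1/2}$.

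Let $x\in D$ be closed, and let $s\le\ell$ be the largest scale with $x\in I_s$. Opening $x$ changes $\Theta$ only on those merging clusters whose diameter is less than $\ell$. If $s<\ell$, all but at most one of the merging clusters lie in $B(x,2s)$, and the diameter of the remaining one grows by at most $6s$. Whether or not $s<\ell$, \eqref{e:counts} gives
\[
 \|\Theta(\omega^x,\cdot)-\Theta(\omega,\cdot)\|^2\le CZ\bigl(s^{91/48-\delta}+(s/\ell)^2\ell^{91/48-\delta}\bigr)\le CZs^{91/48-\delta}.
\]
Summing over $x$ yields $\fE^{\rm env}(\Theta)\le C\,\EE Z^2\sum_{s\le\ell}s^{31/48-2\delta}\le C\ell^{1/2}$.
\end{proof}

Applied to the resting walker, and combined with stationarity and time reversal, (ii) gives for all $s$ and $t$
\begin{equation}\label{e:rest}
 \lim_{k'\to\infty}\limsup_n\EE\,\nu_n\bigl(K_s(k)\setminus K_t(k')\bigr)=0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:tight}]
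By Lemma \ref{L:conf}(i) we may use the $D$-dynamics for a large ball $D$. Compact containment then follows from RSW. By \cite[Theorems 3.9.1 and 3.9.4]{EK}, it suffices to approximate $\phi(X)$, for each $\phi\in\Lip$, in expected supremum norm on $[0,T]$ by a martingale plus the time integral of a process which is bounded uniformly in $n$.

Let $Y_t$ be $F_h(\bX_0)$ plus the sum of the jumps of $F_h(\bX)$ up to time $t$ which are caused by steps of the walk. Then $Y_t+\int_0^tA^h_{\omega_s}\phi(X_s)\,ds$ is a martingale, and $|A^h\phi|\le2/h$. If $S_t$ is the sum of the jumps caused by flips, then
\[ \phi(X_t)-Y_t=S_t+H_h(\bX_t)-H_h(\bX_0)+(\phi-F_h)(\bX_0)+O(h^{1/16}). \]
Lemmas \ref{L:max} and \ref{L:test} give $\bP^k[\sup_{t\le T}|\phi(X_t)-Y_t|]\le Ch^{1/32}$. This proves tightness. Limit paths are continuous because the jumps have size $1/n$.

It remains to show that $\lim_{r\to0}\limsup_n\bP^k(\sup_{s\le t}|X_s-X_0|\le r)=0$ for $t>0$. By Lemma \ref{L:conf}(ii) we may also require that $X_s\in K_s(k')$ for all $s\le t$, with $k'$ fixed. For a ball $B$ of small radius $2r$, let
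\[ \Omega_B:=\{(\omega,x):x\in B,\ \diam C(x)\ge1/k'\}, \]
so that $\mm(\Omega_B)\le Cr^2$ for large $n$. Let $F(\omega,x)$ be the probability of staying in $\Omega_B$ up to time $t$. By the spectral theorem, $\fE(F)\le\mm(\Omega_B)/t$. For $(\omega,x)\in\Omega_B$, an open path of diameter at most $5r$ leads from $x$ to a site outside $B$, where $F=0$. Proposition \ref{P:Z}(b),(c) now gives
\[ \int F\,d\mm\le C\,\EE\Bigl[Zr^{91/48-\delta}\bigl(Zr^{1/2}\E_\omega(F)\bigr)^{1/2}\Bigr]\le Cr^3 . \]
Summing over $O(r^{-2})$ balls completes the proof.
\end{proof}

\section{Identifying the limit}\label{S:ident}

The clusters at different times are different metric spaces. We compare functions on them by regarding them as functions on the plane, defined up to null sets of the mass measure.

\subsection{A notion of convergence}
Let $\mu_{t,k}$ be the restriction of $\mu^{1/k}_t$ to $[-k,k)^2$. For every dyadic square $Q$, (P2) and uniform integrability give
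\begin{equation}\label{e:mass}
 \nu_n(K_t(k)\cap Q)\to\mu_{t,k}(Q)\quad\text{in }L^1(\PP).
\end{equation}
Indeed, by scale invariance almost surely no cluster has diameter exactly $1/k$. The boundary of $Q$ is null because $\EE\mu_{t,k}$ is bounded by a multiple of Lebesgue measure. Testing \eqref{e:rest} on finite dyadic partitions shows that $\EE(\mu_{s,k}-\mu_{t,k'})_+(\R^2)\to0$ as $k'\to\infty$. Hence, for each $t$,
\begin{equation}\label{e:mu}
 \sup_k\mu_{t,k}=\sup_k\mu_{0,k}=\mu\quad\text{almost surely.}
\end{equation}

Put $[g]_{n,k}:=\EE\int_{K_0(k)}|g|\,d\nu_n$ and $[g]_{\infty,k}:=\EE\int|g|\,d\mu_{0,k}$. A \emph{step function} is a finite sum $\sum a_Q\one_Q$ over dyadic squares whose coefficients are bounded functions of $\omega^\infty$. By \eqref{e:mass}, $[\tilde g]_{n,k}\to[\tilde g]_{\infty,k}$ for every step function $\tilde g$.

\begin{definition}[Convergence of functions]
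Let $g_n$ be uniformly bounded random functions on $\T_n$, and let $g$ be a bounded measurable function of $(\omega^\infty,x)$. We write $g_n\to g$ if for all $k$ and $\eta>0$ there is a step function $\tilde g$ with
\[ \limsup_n\,[g_n-\tilde g]_{n,k}\le\eta\qquad\text{and}\qquad[g-\tilde g]_{\infty,k}\le\eta . \]
\end{definition}

By truncation, $\tilde g$ may be given the same bound as $g_n$ and $g$. The first requirement alone implies that a limit exists, because the approximating step functions are Cauchy for each $[\cdot]_{\infty,k}$. The limit is unique $\PP\otimes\mu$-almost everywhere, and $[g_n]_{n,k}\to[g]_{\infty,k}$. By a diagonal argument every bounded $g$ is a limit. Bounded continuous functions converge to themselves. Convergence is preserved by sums, by products, and by uniformly bounded approximation in the seminorms $\limsup_n[\cdot]_{n,k}$.

It is also preserved by integration of a uniformly bounded, jointly measurable family over a parameter $\tau$ in a probability space. To see this, note that the step functions can be taken from a fixed countable family. For each $\tau$ choose the first one which works. Outside a set of $\tau$ of small probability only finitely many are used, and Fatou's lemma applies.

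Call a sequence $P_n$ of random Markov operators preserving $\nu_n$ \emph{confined} if
\[ \lim_{k'\to\infty}\limsup_n\,[P_n\one_{K_0(k')^c}]_{n,k}=0\qquad\text{for every }k. \]

\begin{lemma}[Convergence of operators]\label{L:op}
Suppose that $(P_n)$ is confined and that $P_n\phi$ converges for all $\phi\in\Lip$. Then there is a positive linear operator $P$ with $P1=1$ such that $P_ng_n\to Pg$ whenever $g_n\to g$.
\end{lemma}

In this situation we write $P_n\to P$.

\begin{proof}
As $P_n$ preserves $\nu_n$,
\begin{equation}\label{e:opbound}
 [P_ng]_{n,k}\le[g]_{n,k'}+\|g\|_\infty[P_n\one_{K_0(k')^c}]_{n,k}.
\end{equation}
We may therefore replace $g_n$ by a step function, and then each $\one_Q$ by an element of $\Lip$. The coefficients $a_Q$ commute with $P_n$. Hence $P_ng_n$ converges. By \eqref{e:opbound}, its limit depends only on $g$.
\end{proof}

\subsection{The transition operators of the limit}
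Let $J^{n,h}_t$ and $U^{n,h}_{s,t}$ be the frozen operators for $\omega^n$. Let $U^n_{s,t}$ be the quenched transition operators of $X^n$.

\begin{proposition}[Transition operators]\label{P:U}
For $s\le t$ we have $U^{n,h}_{s,t}\to U^h_{s,t}$ and $U^n_{s,t}\to U_{s,t}$. For all bounded $g$ and all $k$, $[U^h_{s,t}g-U_{s,t}g]_{\infty,k}\to0$ as $h\to0$.
\end{proposition}

All these operators are confined, uniformly in $h$. Indeed, $[P_n\one_{K_0(k')^c}]_{n,k}$ is at most
\[
 \EE\nu_n\bigl(K_0(k)\setminus K_s(k_1)\bigr)+\EE\int_{K_s(k_1)}P_n\one_{K_t(k_2)^c}\,d\nu_n+\EE\nu_n\bigl(K_t(k_2)\setminus K_0(k')\bigr).
\]
Choose $k_1$, $k_2$ and $k'$ in this order, using \eqref{e:rest} and Lemma \ref{L:conf}(ii). For $J^{n,h}_t$, take $s=t$. The middle term is then small by RSW, because the frozen walk stays in its cluster.

\begin{lemma}[A fixed time]\label{L:J}
For all $t$ and $h$ we have $J^{n,h}_t\to J^h_t$. For $\phi\in\Lip$ and dyadic squares $Q\subseteq[-k,k)^2$,
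\begin{equation}\label{e:Jcont}
 \int_QJ^h_t\phi\,d\mu_{t,k}=\sum_{C:\ \diam\pi_C(C)\ge1/k}\ \int_{\pi_C^{-1}(Q)}J^h_C(\phi\circ\pi_C)\,d\mu_C .
\end{equation}
The sum is over the clusters of $\omega^\infty_t$, and $J^h_C$ is the normalized resolvent of the $\CLE$ Brownian motion on $C$.
\end{lemma}

\begin{proof}
Put $v_n:=J^{n,h}_t\phi$. By (P2), $\int_{K_t(k)\cap Q}v_n\,d\nu_n$ converges in $L^1(\PP)$ to the right side of \eqref{e:Jcont}. In view of \eqref{e:mass} and \eqref{e:rest}, it remains to show that $v_n$ is close on $K_t(k)$ to its averages over small squares.

Let $Q$ have small side length $r$. Suppose that an open circuit surrounds $Q$ within distance $\sqrt r$. Then any two sites of $K_t(k)\cap Q$ are joined, through the circuit, by an open path of diameter at most $C\sqrt r$. By Proposition \ref{P:Z}(c), \eqref{e:basic} and \eqref{e:Eh}, the squared oscillation of $v_n$ on $K_t(k)\cap Q$ is then at most $CZr^{1/4}\E(v_n)\le C_hZ^3r^{1/4}$. On the other hand, FKG and RSW give
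\[ \EE\bigl[\nu_n(K_t(k)\cap Q);\text{ there is no such circuit}\bigr]\le Cr^c\,\EE\nu_n(K_t(k)\cap Q). \]
Sum over $Q$ and let $r\to0$.
\end{proof}

\begin{lemma}[Removing the freezing]\label{L:freeze}
For $\phi\in\Lip$, $s\le t$ and every $k$,
\[ \lim_{h\to0}\limsup_n\,[U^n_{s,t}\phi-U^{n,h}_{s,t}\phi]_{n,k}=0 . \]
\end{lemma}

\begin{proof}
By \eqref{e:rest} and stationarity we may take $s=0$. By Lemma \ref{L:conf}, we can make two replacements at an arbitrarily small cost, uniformly in $h$. We use the $D$-dynamics for a large ball $D\supseteq\supp\phi$, and we replace $\phi$ by $f:=\phi\,\one\{\diam C_t(\cdot)\ge1/k'\}$ for a large $k'$. The moments of $\|f\|$ are bounded in $n$. At a further small cost we may thus put $f:=0$ on $\{\|f\|>\Lambda\}$, for a large constant $\Lambda$.

The functions $r\mapsto U^n_{t-r,t}f$ and $r\mapsto U^{n,h}_{t-r,t}f$ solve the two equations of Theorem \ref{T:2} in the time-reversed environment. This environment is again a stationary $D$-dynamics, and $f$ is determined by its initial state. Both solutions are supported in the finite set consisting of $D$ and the adjacent clusters of the configuration outside $D$, so Remark \ref{R:random} applies. Since $f$ is the restriction of $\phi$ to a union of clusters, $h\EE\E^h_t(f)\le h\EE\E^h_t(\phi)\le Ch^{1/16}$ by \eqref{e:Eh}. Theorem \ref{T:2}, applied to $f/\Lambda$, and Corollary \ref{C:drift} give
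\[ \EE\|U^n_{0,t}f-U^{n,h}_{0,t}f\|^2\le Ch^{1/16}. \]
The claim follows from the Cauchy--Schwarz inequality, as $\EE\nu_n(K_0(k))$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:U}]
By Lemma \ref{L:J}, every product of resolvents in \eqref{e:series} converges. Integrating over the Poisson times gives $U^{n,h}_{s,t}\to U^h_{s,t}$. By Lemma \ref{L:freeze}, $U^n_{s,t}\phi$ converges for $\phi\in\Lip$, and its limit is $\lim_{h\to0}U^h_{s,t}\phi$. Lemma \ref{L:op} gives $U^n_{s,t}\to U_{s,t}$. Since confinement is uniform in $h$, \eqref{e:opbound} extends the last claim from $\Lip$ to all bounded $g$.
\end{proof}

\section{Proof of Theorem \ref{T:1}}\label{S:proof}

Choose $k\ge1/\eps$ with $\supp\theta\subseteq[-k,k)^2$. By the Markov property,
\[
 \bQ_n\Bigl[\prod_{i=1}^j\phi_i(X_{t_i})\Bigr]=\int_{\{\diam C_0\ge\eps\}}\theta\;U^n_{0,t_1}\bigl(\phi_1U^n_{t_1,t_2}(\phi_2\cdots U^n_{t_{j-1},t_j}\phi_j)\bigr)\,d\nu_n .
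\]
The integrand converges by Proposition \ref{P:U}. Approximate it by step functions, and use \eqref{e:mass} with the threshold $\eps$ in place of $1/k$. This shows that the integral converges in $L^1(\PP)$ to the right side of \eqref{e:fdd}.

The mean measures $\EE\bQ_n$ are dominated by $\|\theta\|_\infty$ times the law of $X^n$ under $\bP^k$. By Proposition \ref{P:tight} they are tight, and their masses are bounded. So the laws of the random measures $\bQ_n$ are tight. Let $(\omega^\infty,\bQ)$ be a subsequential limit in law of $(\omega^\infty,\bQ_n)$. By Proposition \ref{P:tight}, $\bQ$ has the path properties stated in (i). In particular the cylinder functions above are continuous $\bQ$-almost everywhere, and \eqref{e:fdd} holds. Countably many of these identities determine $\bQ$ as a function of $\omega^\infty$. Hence $\bQ_n\to\bQ$ in probability along the full sequence, which proves (i). The remaining assertions of (ii) are \eqref{e:mu} and Proposition \ref{P:U}.

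For (iii), take $\theta\not\equiv0$. The total masses of the $\bQ_n$ are bounded in $L^2(\PP)$, so $\EE\bQ_n\to\EE\bQ$ weakly. The limit is non-zero by RSW. By translation invariance, the law of $X-X_0$ under the normalized measure $\EE\bQ_n$ is exactly the conditioned law in (iii). \qed

\section{Examples and related work}\label{S:examples}

\subsection{Evolving trees and resistance spaces}
In the compact setting of \cite{ALW,Cro}, Theorem \ref{T:2} gives a time-dependent invariance principle directly. Let $V_n$ be finite subsets of a compact metric space which converge to a set $T$ in the Hausdorff distance. Let measures $\nu_n$ with support $V_n$ converge weakly to a measure $\nu$ with support $T$. On one probability space, let $(c^n_t)$ be conductances on $V_n$ which define connected networks, with resistance metrics $r^n_t$. On a tree, $r^n_t$ is the path metric with edge lengths $1/c^n_t$.

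\begin{cor}[Evolving metrics]
Assume the following.
\begin{enumerate}
\item[(A1)] For each $t$ there is a random resistance metric $r_t$ on $T$ such that, almost surely, $r^n_t(x_n,y_n)\to r_t(x,y)$ whenever $x_n\to x$ and $y_n\to y$.
\item[(A2)] The hypotheses of Theorem \ref{T:2} hold with $\kappa$ independent of $n$ and $\sum_j\kappa(2^{-j})^{1/2}<\infty$.
\end{enumerate}
Then the quenched finite-dimensional distributions of the walks with initial measure $\nu_n$ converge in probability. The limit depends only on $\nu$ and $(r_t)_{t\ge0}$.
\end{cor}

\begin{proof}
By (A1) and \cite{Cro}, almost surely $J^{n,h}_tg_n\to J^h_tg$ uniformly whenever $g_n\to g$ uniformly and $g$ is continuous. Here $J^h_t$ belongs to the motion on $(T,r_t,\nu)$. By \eqref{e:series} and dominated convergence, $(U^{n,h}_{s,t})^*f\to(U^h_{s,t})^*f$ uniformly for continuous $f$. Moreover, $h\E^{n,h}_s(f)\to\langle f,f-J^h_sf\rangle$, which tends to zero with $h$. Apply Theorem \ref{T:2} from time $s$ to a small multiple of $f$. This gives
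\[ \lim_{h=2^{-j}\to0}\ \limsup_n\ \EE\bigl\|(U^n_{s,t})^*f-(U^h_{s,t})^*f\bigr\|^2_{L^2(\nu_n)}=0, \]
where the continuous functions $(U^h_{s,t})^*f$ are extended to the ambient space. In particular they are Cauchy in $L^2(\PP\otimes\nu)$. All the operators are contractions. The statement therefore extends to bounded random continuous $f$, by approximation with finitely many deterministic functions. We can now compose the operators and multiply by continuous functions in between.
\end{proof}

Example \ref{ex:swap} shows that (A2) cannot be dropped.

\begin{example}[Conductances with bounded upward drift]
Let the conductances be functions of a finite Markov chain with generator $\mathcal L$, and suppose that $\mathcal Lc(x,y)\le Kc(x,y)$ for all pairs. Using $v=J^hg$ as a competitor after each transition gives
\[ \mathcal L\E^h(g)\le\sum_{\{x,y\}}\mathcal Lc(x,y)\,\bigl(v(x)-v(y)\bigr)^2\le K\E^h(g). \]
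So (A2) holds with $\kappa(h)=Kh$. This covers trees whose edges stretch at arbitrary rates, and conductances which are martingales with arbitrary correlations. It does not cover percolation, where vanishing conductances become positive.
\end{example}

\subsection{Evolution equations}
Conditions on the time derivative of the resolvent go back to Kato and Tanabe \cite{KT}. One-sided conditions on time-dependent convex functionals were used to construct solutions of evolution equations by Attouch, B\'enilan, Damlamian and Picard \cite{ABDP}. The proof of Theorem \ref{T:2} follows this tradition. Its hypothesis involves only the conditional drift, and it allows the drift to be almost of order $h^{-1}$. The second feature accommodates the term $h^{-7/8}$ in Proposition \ref{P:flip}.

\subsection{Random walks in dynamic environments}
Invariance principles for degenerate time-dependent conductances, such as \cite{ACDS,BR}, concern a fixed ergodic environment and have Brownian limits. The closest earlier results to Theorem \ref{T:1} are \cite{DMMY}, which treats $\gamma=0$, and \cite{GPS18}, which treats the environment without the walk. Grouping flips by the scale on which they are pivotal comes from Kesten \cite{Kes} and from \cite{GPS13,GPS18}, where it controls connection events. Proposition \ref{P:flip} applies this idea to Dirichlet forms, simultaneously for all test functions.

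Gu, Jiang, Peres, Shi, Wu and Yang \cite{Gu} bound the mean squared displacement at criticality, and also use forward and backward martingales. In their site model the walk may leave a closed site. We use the symmetric rates of \cite{DMMY}, and our proof depends on this symmetry. Theorem \ref{T:1} concerns bounded macroscopic times. It does not by itself give the asymptotics of the diffusion constant for small update rates, which would require exchanging the limits in $n$ and $t$.

\end{document}
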